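\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tp}{^{\mathsf T}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Hd}{H^\infty_{\rm div}}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\bn}{\mathbf n}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\adj}{adj}

\title[Singularities near every smooth Euler flow]
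{Finite-time singularities near every smooth Euler flow in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the unforced three-dimensional incompressible Euler equations near an arbitrary smooth solution. On $\R^3$, we prove that the smooth data which blow up in finite time are dense in the topology of all Sobolev norms. On both $\R^3$ and $\T^3$, we prove that every smooth datum has smooth perturbations, arbitrarily small in $C^1$, which blow up in an arbitrarily short time. In particular, every smooth stationary flow, including each Gavrilov flow, is a limit of data that develop singularities. The proofs combine a cascade of short-wave instabilities with a nonlinear shadowing lemma and a Runge-type theorem for nested waves.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

Let $\D$ be $\R^3$ or $\T^3$. The velocity $u$ and pressure $p$ of an ideal fluid in $\D$ satisfy
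\begin{equation}\label{eq:euler}
 \partial_tu+(u\cdot\nabla)u+\nabla p=0,\qquad \Div u=0 .
\end{equation}
Let $\Hd$ be the Fr\'echet space of divergence-free fields belonging to every $H^s(\D)$. Each $u_0\in\Hd$ generates a unique smooth solution on a maximal interval $[0,T^*(u_0))$. We say that $u_0$ \emph{blows up} if $T^*(u_0)<\infty$. The vorticity is then unbounded \cite{BKM}.

\subsection{Short waves and stationary flows}

Let $M(t)$ be the velocity gradient along a particle path. The covector $m$ and the amplitude $v$ of a short wave carried by that particle solve the bicharacteristic--amplitude system \cite{FV,LH}
\begin{equation}\label{eq:ray}
 \dot m=-M\tp m,\qquad
 \dot v=-M v+2\frac{m\cdot Mv}{|m|^2}\,m,\qquad m\cdot v=0 .
\end{equation}
We call a solution with $m\neq0$ a \emph{ray} of $M$, and we call $v$ an \emph{amplitude over} $m$.

Dai \cite{Dai} found exponentially growing rays for a family of Gavrilov's compactly supported stationary flows \cite{Gav}, and deduced exponential growth of the linearized evolution. Behind such results lies a general question, going back to Arnold \cite{Arn} and Yudovich \cite{Yud}: is every three-dimensional ideal flow unstable, and how far does the instability go? We show that every flow is unstable, and that the instability can go as far as a singularity.

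\subsection{Main results}

\begin{theorem}\label{thm:smooth}
The data that blow up are dense in $\Hd(\R^3)$. More precisely, there is $w_0\in\Hd(\R^3)$ with the following property. For every $u_0\in\Hd(\R^3)$ and every $0<T<T^*(u_0)$, there are points $R_j\in\R^3$ and fields $r_j\to0$ in $\Hd(\R^3)$ such that
\begin{equation}\label{eq:lifespan}
 T^*\bigl(u_0+T^{-1}w_0(\cdot-R_j)+r_j\bigr)\longrightarrow T .
\end{equation}
\end{theorem}

Density follows from \eqref{eq:lifespan} by letting $T\to\infty$ when $T^*(u_0)=\infty$. In Theorem~\ref{thm:smooth} the singularity forms far from the bulk of the given flow. The next theorem places it inside the flow, and also covers the torus.

\begin{theorem}\label{thm:lip}
Let $\D=\R^3$ or $\T^3$. For every $u_0\in\Hd(\D)$, $x_0\in\D$ and $\varepsilon>0$, there is $\widetilde u_0\in\Hd(\D)$ with
\[
 \|\widetilde u_0-u_0\|_{C^1}+\|\widetilde u_0-u_0\|_{L^2}<\varepsilon,
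 \qquad T^*(\widetilde u_0)<\varepsilon .
\]
The vorticity is unbounded along a particle path starting within distance $\varepsilon$ of $x_0$.
\end{theorem}

Taking $u_0=0$, we see that the energy and the $C^1$ norm of a smooth datum give no lower bound on its lifespan. Theorem~\ref{thm:lip} is sharp on the H\"older scale, by local well-posedness in $C^{1,\alpha}$ for $\alpha>0$.

\begin{corollary}\label{cor:main}
\textup{(i)} No stationary solution in $\Hd(\R^3)$ is Lyapunov stable in any $H^s$, $s>5/2$. No stationary solution in $\Hd(\R^3)$ or $\Hd(\T^3)$ is Lyapunov stable in $C^1$ or in the maximum norm of the vorticity.

\textup{(ii)} For $u_0$ in a residual subset of $\Hd(\R^3)$,
\[
 \sup_{0\le t<T^*(u_0)}\|\curl u(t)\|_{L^\infty}=\infty .
\]
\end{corollary}

We do not prove density in $\Hd(\T^3)$, and we do not claim that blow-up is an open property.

\subsection{Motivation of the main results}

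A short wave may have tiny velocity and a large gradient. That gradient is a shear, which can amplify a still shorter wave. Repeating this infinitely often in finite time produces a singularity.

The main obstruction is that a shear of size $h$ may amplify errors at rate $h$, whereas the chosen wave grows only at a rate of order $\sqrt h$. The obstruction disappears if the pressure Hessian is bounded \emph{from above}. On short time intervals the action is then coercive, and an approximate solution lies near an exact one with only polynomial loss (Lemma~\ref{lem:shadow}). This leads to a blow-up criterion, Theorem~\ref{thm:criterion}, which assumes no symmetry and involves finitely many derivatives. Theorem~\ref{thm:smooth} follows because the criterion survives the addition of an arbitrary distant flow.

Theorem~\ref{thm:lip} needs a further idea, since the first shear is not small in $C^1$. We nest many weak waves whose gradients nearly cancel at time zero but not afterwards. Polynomial approximation on an arc shows that they can create any prescribed planar stretching (Lemma~\ref{lem:runge}). This strain grows the first shear from a negligible seed.

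\subsection{Relation to prior work}

Nonlinear instability has been derived from spectral instability in \cite{FSV}. Norm inflation in $C^1$ was proved by Bourgain--Li \cite{BL} and Elgindi--Masmoudi \cite{EM}; Theorem~\ref{thm:lip} replaces inflation by blow-up. Elgindi \cite{Elg} constructed singularities from $C^{1,\alpha}$ data, and C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} used a cascade of vortex layers to obtain blow-up with a force. Exact waves on linear flows and their secondary instabilities appear in \cite{CC,LF}.

The closest work is that of OpenAI \cite{OAI}, which announced the existence of smooth data that blow up for \eqref{eq:euler}. Our cascade follows the architecture of that work as we understand it. We claim no novelty for the following ingredients:
\begin{itemize}
\item the successive amplification of shear waves, and the limiting equation \eqref{eq:V} that governs it;
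\item the use of a skewed wave profile to preserve an upper bound on the pressure Hessian;
\item the use of two-point problems for the displacement.
\end{itemize}
No statement of \cite{OAI} is used, and all of these steps are proved below. The coercivity of the action is classical \cite{Bre}, as is the absence of derivative loss in Lagrangian variables \cite{EbM}. The contributions here are Theorems~\ref{thm:smooth} and~\ref{thm:lip}, together with the shadowing and Runge-type lemmas on which they rest.

Section~\ref{sec:lag} proves the shadowing lemma, and Section~\ref{sec:wave} uses it to add one wave to an exact solution. Section~\ref{sec:growth} analyzes \eqref{eq:ray} over a strong shear. Section~\ref{sec:smooth} iterates the construction and proves Theorem~\ref{thm:smooth}. Section~\ref{sec:lip} proves Theorem~\ref{thm:lip} and the corollary. Appendix~\ref{app} lists the classical facts that we use.

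\section{Lagrangian geometry and the linearized operator}\label{sec:lag}

From now on $\D$ is $\R^3$ or a cubic torus of side at least one. No constant depends on the side. Let $\PP$ be the Leray projection and $\QQ=\Id-\PP$.

\subsection{Maps and their defects}

A \emph{map} on $I=[t_0,T]$ is a function $X(t,a)=a+\zeta(t,a)$ with $\zeta\in C^2(I;H^s)$ for all $s$. Dots denote time derivatives at fixed label $a$. Set
\[
 F=D_aX,\qquad M=\dot FF^{-1},\qquad H=-\ddot FF^{-1}=-\dot M-M^2 .
\]
For $K\ge0$ we write $H\le K$ if $Hy\cdot y\le K|y|^2$ for all $t,a,y$. The \emph{defect} of $X$ is
\[
 \Psi(X)=\bigl(\PP(F\tp\ddot X),\ \nabla\Delta^{-1}(\det F-1)\bigr),
\]
and $X$ is an \emph{Euler flow} if $\Psi(X)=0$. In that case each $X(t,\cdot)$ is a volume-preserving diffeomorphism and $u=\dot X\circ X^{-1}$ solves \eqref{eq:euler}. Moreover $M=Du\circ X$, and $H=\nabla^2p\circ X$ is symmetric.

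We use the norms
\[
 \|\eta\|_s=\max_{i\le2}\sup_I\|\partial_t^i\eta\|_{H^s},\qquad
 [X]_s=\max_{i\le2}\sup_I\bigl(\|\partial_t^iF\|_{L^\infty}+\|\nabla^2\partial_t^iF\|_{H^s}\bigr).
\]
For pairs such as $\Psi(X)$ we put $\|(f,g)\|_s=\sup_I\|f\|_{H^s}+\|g\|_s$. For $s\ge2$, the quantity $[X]_s$ controls $F,\dot F,\ddot F$ in $W^{s,\infty}$.

The \emph{zoom} $X\mapsto r^{-1}X(t,ra)$, with $0<r\le1$, takes Euler flows to Euler flows. It preserves the values of $F,M,H$, and it multiplies the second term of $[X]_s$ by at most $r^{1/2}$.

The identity $(D\eta)\tp\ddot X=\nabla(\eta\cdot\ddot X)-\ddot F\tp\eta$ and Piola's identity give
\begin{equation}\label{eq:expand}
\begin{gathered}
 \Psi(X+\eta)-\Psi(X)=\Bigl(\PP\bigl[F\tp\ddot\eta-\ddot F\tp\eta+(D\eta)\tp\ddot\eta\bigr],\ \QQ Z\Bigr),\\
 Z=\int_0^1\adj(F+\lambda D\eta)\,\eta\dd\lambda .
\end{gathered}
\end{equation}
For $\eta=Fz$, the linear term in the square bracket is
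\[
 \LL z=F\tp(\partial_t^2+H\tp)(Fz)
 =F\tp F\ddot z+2F\tp\dot F\dot z+(F\tp\ddot F-\ddot F\tp F)z .
\]
The last coefficient vanishes for Euler flows.

In a bound of the form $P^C$, with $P\ge2$, the exponent depends only on the orders of differentiation and expansion involved. Multiplicative constants are absorbed into it.

\subsection{The linear problem}

\begin{lemma}\label{lem:linear}
Let $s\ge3$, $\det F\ge\frac12$ and $[X]_s\le P$. Assume one of the following.
\begin{enumerate}
\item[(H)] $H\le K$, $K|I|^2\le4$, and $P^{-1}\le|I|\le1$.
\item[(B)] $|F|+|\dot F|+|\ddot F|\le A$, and $P$ is sufficiently large in terms of $A$ and $I$.
\end{enumerate}
In case \textup{(H)} require $\PP z=0$ at both ends of $I$. In case \textup{(B)} require $\PP z=\PP\dot z=0$ at $t_0$. Then, for $f\in C(I;\PP H^s)$ and $g\in C^2(I;\QQ H^s)$, the problem
\[
 \PP\LL z=f,\qquad \QQ z=g
\]
has a unique solution, and $\|z\|_s\le P^C\|(f,g)\|_s$.
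\end{lemma}

\begin{proof}
After subtracting $g$ we may assume $\QQ z=0$. The operator $\PP F\tp F\PP$ is coercive on $\PP L^2$. By difference quotients, its inverse has norm at most $P^C$ on $\PP H^s$.

In case (H), Poincar\'e's inequality in time gives, for $z\in H_0^1(I;\PP L^2)$,
\[
 \int_I\!\int_\D\bigl(|\partial_t(Fz)|^2-HFz\cdot Fz\bigr)
 \ge\Bigl(1-\frac4{\pi^2}\Bigr)\|\partial_t(Fz)\|_{L^2_{t,a}}^2
 \ge P^{-C}\|z\|_{H^1_tL^2_a}^2 .
\]
The Lax--Milgram theorem yields a unique weak solution. Translations in $a$ preserve the constraint and the boundary conditions. Difference quotients therefore bound the solution in $H^1(I;H^s)$, each derivative costing a power of $P$. Solving the equation for $\ddot z$ bounds $z$ first in $H^2(I;H^s)$ and then in $C^2(I;H^s)$.

In case (B) the equation is a linear ODE in $\PP L^2$. Its propagator is bounded in terms of $A$ and $I$, hence by $P$. Each derivative $\partial_a^\alpha z$ solves the same ODE with a source involving lower derivatives, and we conclude by induction.
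\end{proof}

\subsection{Shadowing}

\begin{lemma}\label{lem:shadow}
Let $s\ge3$ and $[X]_{s+2}\le Q$. Suppose that $X$ satisfies, with $Q$ in place of $P$, either \textup{(B)}, or \textup{(H)} with $K|I|^2\le3$. There is $C_s$ such that, if
\[
 \|\Psi(X)\|_{s+2}\le\delta\le Q^{-C_s},
\]
then there is an Euler flow $X'$ on $I$ with
\begin{equation}\label{eq:shadow}
 \|X'-X\|_s\le\delta^{1/2},\qquad
 [X']_n\le(n/\delta)^{Cn}\quad\text{for all }n\ge2 .
\end{equation}
The last exponent $C$ is absolute.
\end{lemma}

\begin{proof}
The nonlinear terms in \eqref{eq:expand} lose no derivatives. Indeed,
\[
 \|\PP f\|_{H^s}\lesssim\|f\|_{L^2}+\|\curl f\|_{H^{s-1}},\qquad
 \|\QQ f\|_{H^s}\lesssim\|f\|_{L^2}+\|\Div f\|_{H^{s-1}} .
\]
The curl of $(D\eta)\tp\ddot\eta$ is $\sum_i\nabla\ddot\eta_i\times\nabla\eta_i$. The divergence of the nonlinear part of $Z$ is $F:\operatorname{cof}D\eta+\det D\eta$. Since $H^{s-1}$ is an algebra, these terms are bounded quadratic and cubic forms for $\|\cdot\|_s$, with norms at most $Q^C$.

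Let $X^\flat$ be obtained by a smooth Fourier cutoff of $\zeta$ at frequency $1/\delta$. Then $\|X-X^\flat\|_{s+2}\le C\delta Q$. Thus $\|\Psi(X^\flat)\|_{s+2}\le\delta Q^C$, and Lemma~\ref{lem:linear} applies to $X^\flat$. We seek $X'=X^\flat+F^\flat z$. By \eqref{eq:expand}, the equation $\Psi(X')=0$ reads
\begin{equation}\label{eq:fixed}
 (\PP\LL^\flat z,\QQ z)=-\Psi(X^\flat)-\bigl(0,\QQ[(\det F^\flat-1)z]\bigr)-\mathcal N(z),
\end{equation}
where $\mathcal N$ collects the quadratic and cubic terms.

We solve \eqref{eq:fixed} in the norm
\[
 \|z\|_*=\sum_\alpha\frac{\delta^{2|\alpha|}}{\alpha!}\|\partial_a^\alpha z\|_s .
\]
The defect $\Psi(X^\flat)$ and all coefficients in \eqref{eq:fixed} have frequencies at most $C/\delta$. By Bernstein's inequality, applying $\partial_a^\alpha$ to them costs at most $(C/\delta)^{|\alpha|}$. By Leibniz' rule, the multilinear bounds therefore persist for $\|\cdot\|_*$.

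So does the bound of Lemma~\ref{lem:linear}. To see this, apply that lemma to each $\partial_a^\alpha z$ and take partial sums over $|\alpha|\le n$. The commutators contribute at most $\delta Q^C$ times the partial sum being estimated, and they are absorbed.

The constant and linear terms on the right of \eqref{eq:fixed} have size $\delta Q^C$. For large $C_s$, the contraction principle gives a solution with $\|z\|_*\le\delta Q^C$. Both bounds in \eqref{eq:shadow} follow.
\end{proof}

\section{Adding a short wave to an exact solution}\label{sec:wave}

\subsection{The effect along one particle}

Fix a label of an Euler flow and a ray $(m,v)$ of the corresponding $M$. Then $m=F^{-\mathsf T}\xi_0$ for a constant vector $\xi_0$. Put
\[
 z=\int_{t_0}^tF^{-1}v\dd t',\qquad y=Fz .
\]
We have $\xi_0\cdot z=m\cdot y=0$, $\dot y-My=v$ and $\ddot y+Hy=\dot v+Mv$. Hence, for any constant $\vartheta$, the curve
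\begin{equation}\label{eq:move}
 F^\vartheta=F+\vartheta\,y\otimes\xi_0=(\Id+\vartheta\,y\otimes m)F
\end{equation}
has determinant one, and
\begin{equation}\label{eq:MH}
 M^\vartheta=M+\vartheta\,v\otimes m,\qquad
 H^\vartheta=H-2\vartheta\,(m\cdot Mv)\frac{m\otimes m}{|m|^2}.
\end{equation}
If $\vartheta\ge0$ and $m\cdot Mv\ge0$, the wave can only decrease the pressure Hessian.

Note also that $\LL z=F\tp(\dot v+Mv)$. Thus, for $z\perp\xi_0$, the amplitude equation for $v=F\dot z$ is equivalent to $\Pi\LL z=0$, where $\Pi$ is the orthogonal projection onto $\xi_0^\perp$.

\subsection{The quantitative construction}

For large $L$ we write
\begin{equation}\label{eq:scales}
 P=e^L,\qquad k=e^{L^2},\qquad \sigma(L)=\lfloor\log L\rfloor .
\end{equation}

\begin{proposition}\label{prop:wave}
Fix $C_0$. There is a nondecreasing function $N=N(L)\to\infty$ such that the following holds for all large $L$.

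Let $X$ be an Euler flow on $I=[t_0,T]$ with $|I|\le1$, $[X]_{\sigma(L)}\le P$, $H\le K$ and $K|I|^2\le2$. Let $t_1\in[t_0+P^{-1},T]$, and let $g:I\to(0,1]$ be nondecreasing and constant on $[t_0,t_1]$. Let $(m,v)$ be a ray of $M(\cdot,0)$ with $|m(t_1)|=1$. Assume that
\begin{enumerate}
\item[(i)] $|v|\le P^{C_0}g$ and $m\cdot Mv\ge-P^{-1}$ on $I$;
\item[(ii)] every amplitude $w$ over $m$ satisfies $|w(t)|\le P^{C_0}\frac{g(t)}{g(t')}|w(t')|$ for $t_1\le t'\le t\le T$.
\end{enumerate}
Then there is an Euler flow $X'$ on $I$ such that
\begin{gather}
 [X']_{\sigma(L^3)}\le\tfrac12e^{L^3},\qquad H'\le K+5P^{-1},\label{eq:out1}\\
 M'(t,0)=M(t,0)+v\otimes m+E,\qquad |E|+|\dot E|\le P^{-3},\label{eq:out2}\\
 \|X'-X\|_N\le k^{-1/2}+k^Ng(t_0)\quad\text{on }[t_0,t_1].\label{eq:out3}
\end{gather}
\end{proposition}

\begin{proof}
We first treat $N\ge3$ as fixed.

\emph{Step 1: the transverse problem.}
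Let $\xi_0=F(t,0)\tp m(t)$, so that $P^{-C}\le|\xi_0|\le P^C$. For each label $a$ consider the ODE
\begin{equation}\label{eq:transverse}
 \Pi\LL z=f,\qquad z\perp\xi_0,\qquad z(t_0)=z(t_1)=0 .
\end{equation}
On $[t_0,t_1]$ this is a two-point problem. The proof of Lemma~\ref{lem:linear}(H), with $\Pi$ in place of $\PP$, solves it with loss $P^C$.

On $[t_1,T]$ we continue the solution forward. The equation is a first-order system for $\dot z$, and at $a=0$ its propagator is bounded by $P^Cg(t)/g(t')$. The coefficients at $a$ differ from those at $0$ by at most $P^C|a|$. By Duhamel's formula the same bound holds for $|a|\le r_0$, where $r_0$ is a fixed negative power of $P$.

We now differentiate \eqref{eq:transverse} in $a$ and use the monotonicity of $g$. If $f$ and its $a$-derivatives up to a given order are bounded by $P^Cg(t)$ for $|a|\le r_0$, then so are $z,\dot z,\ddot z$ and their $a$-derivatives.

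Let $z^0=\int_{t_0}^tF(t',0)^{-1}v\dd t'$. Subtract from $z^0$ the solution of \eqref{eq:transverse} with $f=\Pi\LL z^0$. We obtain a solution $z^*(t,a)$ of $\Pi\LL z^*=0$ with the same weighted bounds and with $z^*(t,0)=z^0(t)$.

For the corresponding rays at the label $a$, we have $|m\cdot Mv|\le P^{C_1}$. We also have $m\cdot Mv\ge-2P^{-1}$ when $|a|\le r_1$, for a fixed negative power $r_1\le r_0$ of $P$. Choose a cutoff $0\le\chi\le1$ supported in $|a|<r_1$ with $\chi(0)=1$. Choose a periodic profile $\phi(\theta)$ of mean zero with
\begin{equation}\label{eq:profile}
 -P^{-C_1-1}\le\phi'\le1,\qquad\phi'(0)=1 .
\end{equation}
Each derivative of $\chi$ and $\phi$ can be bounded by a power of $P$.

\emph{Step 2: the expansion.}
We look for a displacement
\[
 \eta=\sum_{j=1}^nk^{-j}\eta_j(t,a,\theta),\qquad \eta_j=Fz_j,\qquad \theta=k\,\xi_0\cdot a .
\]
Bars and tildes denote the mean and the oscillating part in $\theta$. In \eqref{eq:expand}, replace $\nabla$ by $\nabla_a+k\xi_0\partial_\theta$, write $Z=\sum k^{-j}Z_j$, and introduce a pressure $\sum k^{-j}\pi_j$ with $\widetilde\pi_1=0$. The equations at order $j$ are
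\begin{gather}
 \LL z_j+\nabla_a\pi_j+\sum_{i+l=j}(D_a\eta_i)\tp\ddot\eta_l
 +\xi_0\Bigl(\partial_\theta\pi_{j+1}+\sum_{i+l=j+1}\partial_\theta\eta_i\cdot\ddot\eta_l\Bigr)=0,\label{eq:Aj}\\
 \xi_0\cdot\partial_\theta Z_j+\Div_a\widetilde Z_{j-1}=0,\qquad \Div_a\overline Z_j=0,\label{eq:Bj}
\end{gather}
with $Z_0=0$. The coefficient $Z_j$ depends only on $\eta_1,\dots,\eta_j$, and it has two further properties.

First, $\xi_0\tp\adj(F+w\otimes\xi_0)=\xi_0\tp\adj F$ for any matrix $F$ and vector $w$. Hence $\xi_0\cdot(Z_j-z_j)$ depends only on the $\eta_i$ with $i<j$.

Second, $\overline\eta_j$ enters $Z_j$ only through $\int_0^1\adj(F+\lambda\partial_\theta\eta_1\otimes\xi_0)\dd\lambda\;\overline\eta_j$. This adjugate is affine in $\partial_\theta\eta_1$, which has mean zero. Hence $\overline Z_j-\overline z_j$ does not depend on $\overline\eta_j$. For the same reason, the mean of the last sum in \eqref{eq:Aj} does not depend on $\overline\eta_j$.

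Suppose that $\eta_i$ is known for $i<j$, and that $\widetilde\pi_j$ is known. We solve in the following order.
\begin{enumerate}
\item The first equation in \eqref{eq:Bj} determines $\xi_0\cdot\widetilde z_j$.
\item Applying $\Pi$ to the oscillating part of \eqref{eq:Aj} gives a problem \eqref{eq:transverse} for $\Pi\widetilde z_j$, with $\theta$ as a parameter. For $j=1$ the equation is homogeneous, and we take instead $\widetilde z_1=\chi(a)\phi(\theta)z^*$.
\item The mean of \eqref{eq:Aj} and the second equation in \eqref{eq:Bj} prescribe $\PP\LL\overline z_j$ and $\QQ\overline z_j$. Lemma~\ref{lem:linear} determines $\overline z_j$, and then $\nabla_a\overline\pi_j$.
\item The $\xi_0$-component of the oscillating part of \eqref{eq:Aj} determines $\widetilde\pi_{j+1}$.
\end{enumerate}
Every oscillating source term contains an oscillating factor, and $g\le1$. By induction, all oscillating terms are supported in $|a|\le r_1$ and are bounded by $P^Cg(t)$, together with any fixed number of derivatives in $(a,\theta)$. All mean terms are bounded by $P^C$ in any fixed Sobolev norm. These bounds include two time derivatives of each $\eta_j$.

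\emph{Step 3: the approximate flow.}
Let $X^{\rm app}=X+\eta$. The remaining error in the momentum equation has order $k^{-n-1}$. The error in the determinant is $k^{-n}\Div_a\widetilde Z_n$ plus the divergence of a field of order $k^{-n-1}$. The first of these terms has bounded support, so its image under $\nabla\Delta^{-1}$ is controlled in $L^2$ by Sobolev's inequality. Substituting $\theta=k\xi_0\cdot a$, we obtain
\[
 \|\Psi(X^{\rm app})\|_{N+2}\le P^Ck^{N+2-n},\qquad [X^{\rm app}]_{N+2}\le P^Ck^{N+4}.
\]
Moreover, uniformly in $a$,
\begin{equation}\label{eq:Fapp}
 F^{\rm app}=F+\chi\phi'\,(Fz^*)\otimes\xi_0+O(P^Ck^{-1})\quad\text{in }C^2(I).
\end{equation}
Thus \eqref{eq:MH} holds at every label, with $\vartheta=\chi\phi'$, up to an error $P^Ck^{-1}$. By \eqref{eq:profile}, this gives $H^{\rm app}\le K+4P^{-1}+P^Ck^{-1}$.

\emph{Step 4: the exact flow.}
Put $Q=k^{N+5}$ and $\delta=k^{N+3-n}$. Fix $n=n(N)$ so large that $\delta\le\min(Q^{-C_N},k^{-2})$. The construction has used finitely many derivatives of $X$ and finitely many exponents $C$, all determined by $N$. We now let $N(L)\to\infty$ so slowly that these numbers, and $n$, are at most $\sigma(L)$. Then $P^C=k^{o(1)}$ throughout.

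Lemma~\ref{lem:shadow} gives an Euler flow $X'$ with $\|X'-X^{\rm app}\|_N\le k^{-1}$ and
\[
 [X']_{\sigma(L^3)}\le\exp(CL^2\log^2L).
\]
Hence \eqref{eq:Fapp} also holds for $F'$, which proves \eqref{eq:out1} and \eqref{eq:out2}. On $[t_0,t_1]$, the mean part of $\eta$ has $H^N$ norm at most $P^Ck^{-1}$. The oscillating part has $H^N$ norm at most $P^Ck^{N-1}g(t_0)$. This proves \eqref{eq:out3}.
\end{proof}

When the frequency may be arbitrarily large, no hypothesis is needed on the flow or on the ray.

\begin{corollary}\label{cor:wave}
Let $X$ be an Euler flow on any compact interval, $(m,v)$ a ray of $M(\cdot,0)$, and $\varepsilon>0$. Define $y$ and $\xi_0$ as in \eqref{eq:move}. There are an Euler flow $X'$ and a function $\vartheta:\D\to[0,1]$, with $\vartheta(0)=1$ and $\vartheta=0$ for $|a|\ge\varepsilon$, such that
\[
 \sup_a\|F'(\cdot,a)-F(\cdot,a)-\vartheta(a)\,y\otimes\xi_0\|_{C^2(I)}<\varepsilon,\qquad
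 \|X'-X\|_{C^1(I;L^2\cap L^\infty)}<\varepsilon .
\]
\end{corollary}

\begin{proof}
Repeat the preceding proof with $N=3$ and $g=1$, and let $L\to\infty$. Solve the transverse equation forward from zero data at $t_0$, and use alternative (B) in Lemmas~\ref{lem:linear} and~\ref{lem:shadow}. This is allowed because, by \eqref{eq:Fapp}, $F^{\rm app}$ and its two time derivatives are bounded independently of $L$. Take $\vartheta=\max(\chi\phi',0)$.
\end{proof}

\section{Growth for the bicharacteristic--amplitude system over a strong shear}\label{sec:growth}

\subsection{Shears of level \texorpdfstring{$L$}{L}}

In addition to \eqref{eq:scales}, put
\[
 h=\exp(L^{1/3}),\qquad G=\exp(L^{1/6}).
\]
Let $X$ be an Euler flow on $I=[t_0,T]$, with $2h^{-1/4}\le|I|\le1$, and let $t_1=T-h^{-1/4}$. We say that $X$ \emph{carries a shear of level $L$} if the following three conditions hold.
\begin{enumerate}
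\item[(S1)] $[X]_{\sigma(L)}\le e^L$.
\item[(S2)] For $|t-t_1|\le h^{-1/4}$,
\[
 M(t,0)=B+v\otimes m+E,\qquad |B|+|\dot B|\le G,\qquad |E|+|\dot E|\le h^{-2},
\]
where $(m,v)$ is a ray of $B$ with $|m||v|=h$ at $t_1$.
\item[(S3)] Let $\bp=m/|m|$, $\bq=v/|v|$ and $\bn=\bp\times\bq$. At $t_1$,
\[
 \bp\cdot B\bq=\gamma,\qquad \bn\cdot B\bq=\beta\gamma,\qquad
 L^{-1}\le\gamma\le L,\qquad \tfrac12L^{-6}\le\beta\le2L^{-6}.
\]
\end{enumerate}
The goal of this section is the following step from $L$ to $L^3$.

\begin{proposition}\label{prop:step}
Let $L$ be large. Suppose that $X$ carries a shear of level $L$ on $I=[t_0,T]$, with $H\le K$ and $K|I|^2\le2$. Then there is an Euler flow $X'$ carrying a shear of level $L^3$ on an interval $[t_0,T']\subset I$, at a time $t_1'>t_1$, such that
\[
 H'\le K+5e^{-L},\qquad \|X'-X\|_{N(L)}\le2e^{-L^2/2}\quad\text{on }[t_0,t_1].
\]
The bound in \textup{(S1)} and the bound on $E$ in \textup{(S2)} hold for $X'$ with an extra factor $\frac12$.
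\end{proposition}

We assume these hypotheses for the rest of the section and write $M=M(\cdot,0)$. Subscripts denote components in the moving frame $(\bp,\bq,\bn)$; for example, $B_{pq}=\bp\cdot B\bq$. Let $\xi$ be the covector of $M$ with $\xi(t_1)=\bn(t_1)$.

\subsection{An amplitude with controlled history}

We need an amplitude that grows after $t_1$ and was not exponentially larger before $t_1$.

\begin{lemma}\label{lem:history}
There is an amplitude $w$ over $\xi$ such that $|w|\le P^C$ on $[t_0,t_1]$ and
\[
 w_q(t_1)=1,\qquad w_p(t_1)\le CG/h .
\]
\end{lemma}

\begin{proof}
Given $y_1\perp\bn(t_1)$, minimize $\int_{t_0}^{t_1}(|\dot y|^2-Hy\cdot y)\dd t$ among curves $y\perp\xi$ with $y(t_0)=0$ and $y(t_1)=y_1$. Since $K|I|^2\le2<\pi^2/4$, this form is positive definite on curves vanishing at $t_0$. The minimizer satisfies $\ddot y+Hy\parallel\xi$, so $w=\dot y-My$ is an amplitude over $\xi$. The two-point estimate for \eqref{eq:transverse} gives $|w|\le P^C|y_1|$.

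The minimum equals $\Lambda y_1\cdot y_1$. Here $\Lambda$ is symmetric and nonnegative on $\bn^\perp$, and $\Lambda y_1$ is the projection of $\dot y(t_1)$ onto $\bn^\perp$.

To bound $\Lambda$, let $Y=F(t)F(t_1)^{-1}y_1$. Let $\psi$ vanish before $t_1-h^{-1}$ and increase linearly to $\psi(t_1)=1$. Since $\ddot Y+HY=0$, the action of $\psi Y$ is
\[
 \int\dot\psi^2|Y|^2\dd t+y_1\cdot M(t_1)y_1 .
\]
By (S2), $|M|\le Ch$ on the support of $\psi$. Hence $0\le\Lambda\le Ch$.

We have $w(t_1)=\mathsf Ry_1$, where $\mathsf R=\Lambda-h\,\bq\otimes\bp+O(G)$. If $\Lambda_{pq}\le h/2$, then $\mathsf R_{qp}\le-h/3$ and $\mathsf R_{pp}\ge-CG$, and we take $y_1=\bp/\mathsf R_{qp}$. Otherwise
\[
 \det\mathsf R=\det\Lambda+h\Lambda_{pq}+O(Gh)\ge h^2/3,
\]
and we take $y_1=\mathsf R^{-1}\bq$. In both cases $|y_1|\le C/h$.
\end{proof}

\subsection{Reduction to a scalar equation}

Define
\[
 \kappa=\sqrt{\beta\gamma/h},\qquad x=\sqrt{\beta\gamma h}\,(t-t_1),\qquad \mathsf D=1+x^4 .
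\]
We work on $0\le x\le2L^9$, and a prime on $\xi,V,W$ denotes $\mathrm d/\mathrm dx$. The symbol $\mathcal E$ stands for any quantity bounded by $h^{-1/2}(GL)^C$. It is $O(h^{-1/3})$, and hence smaller than every negative power of $L$. On this range $t-t_1=\mathcal E$, so the range lies inside the window of (S2).

\begin{lemma}\label{lem:reduce}
Write $\xi_q=\kappa\widehat\xi$. For any amplitude $w$ over $\xi$, write $w_q=V$ and $w_p=\kappa W$. Then
\begin{equation}\label{eq:xi}
 (\xi_p,\widehat\xi,\xi_n)=(x^2,-2x,1)+\mathcal E .
\end{equation}
Up to errors $\mathcal E|(V,W)|$, we have $w_n/\kappa=2xV-x^2W$ and
\begin{gather}
 \xi\cdot Mw=\gamma\bigl[(x^2+\beta)V-2\beta xW\bigr],\label{eq:J}\\
 V'=-W,\qquad
 W'=-\frac2\beta V+\frac{2x^2}{\beta\mathsf D}\bigl[(x^2+\beta)V-2\beta xW\bigr].\label{eq:VW}
\end{gather}
\end{lemma}

\begin{proof}
The ray equations for $B$ give
\[
 \dot\bp=-B_{pq}\bq-B_{pn}\bn,\qquad
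 \dot\bq=B_{pq}\bp-B_{nq}\bn,\qquad
 \dot\bn=B_{pn}\bp+B_{nq}\bq .
\]
Since $|B|+|\dot B|\le G$, on our range
\[
 |m||v|=h(1+\mathcal E),\qquad B_{pq}=\gamma+\mathcal E,\qquad B_{nq}=\beta\gamma+\mathcal E .
\]
The covector equation for $M$ has the components
\begin{gather*}
 \dot\xi_p=-|m||v|\,\xi_q+O(G)|\xi|,\qquad \dot\xi_n=O(G)|\xi|,\\
 \dot\xi_q=-B_{qq}\xi_q-2B_{nq}\xi_n+O(h^{-2})|\xi| .
\end{gather*}
In the last equation, the terms $B_{pq}\xi_p$ coming from $M\tp\xi$ and from $\dot\bq$ have cancelled. Since $\partial_t=(\beta\gamma/\kappa)\partial_x$, we obtain $\xi_p'=-\widehat\xi$, $\widehat\xi'=-2\xi_n$ and $\xi_n'=0$, with coefficient errors $\mathcal E$. The unperturbed system is nilpotent, so its propagator is bounded by $L^C$. Duhamel's formula gives \eqref{eq:xi}.

The formula for $w_n$ follows from $\xi\cdot w=0$. Up to errors $\mathcal E|(V,W)|$,
\[
 \xi\cdot Mw=h\xi_qw_p+(B_{pq}\xi_p+B_{nq}\xi_n)V,
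\]
which is \eqref{eq:J}. Finally,
\begin{align*}
 \dot w_q&=-|m||v|\,w_p+O(GL^C)|(V,W)|,\\
 \dot w_p&=-2B_{pq}V+2(\xi\cdot Mw)\,\xi_p/|\xi|^2+\mathcal E|(V,W)| .
\end{align*}
Rescaling these two equations gives \eqref{eq:VW}.
\end{proof}

Without the errors, \eqref{eq:VW} is the equation
\begin{equation}\label{eq:V}
 (\mathsf DV')'=(\mu^2-2x^2)V,\qquad \mu=\sqrt{2/\beta}\ge L^3 .
\end{equation}
Put $U=\mathsf D^{1/4}V$ and $s(x)=\int_0^x\mathsf D^{-1/2}$, and note that $s$ is bounded. Using $(\mathsf D^{1/4})_{ss}=(2x^2+x^2/\mathsf D)\mathsf D^{1/4}$, we find
\begin{equation}\label{eq:U}
 U_{ss}=\bigl(\mu^2+x^2/\mathsf D\bigr)U,\qquad 0\le x^2/\mathsf D\le\tfrac12 .
\end{equation}

\begin{lemma}\label{lem:growth}
Every amplitude over $\xi$ satisfies
\[
 |(V,W)(x)|\le L^Ce^{\mu(s(x)-s(x_1))}|(V,W)(x_1)|,\qquad 0\le x_1\le x\le2L^9 .
\]
Normalize the amplitude of Lemma~\ref{lem:history} by $|(V,W)(0)|=1$. For $1\le x\le2L^9$ it satisfies $V\ge L^{-C}e^{\mu s}$ and $\xi\cdot Mw>0$. At $x=L^9$,
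\begin{equation}\label{eq:renew}
 \frac{\xi\cdot Mw}{|\xi||w|}=\gamma\,(1+o(1)),\qquad
 \frac{(\xi\times w)\cdot Mw}{|\xi||w|^2}=\gamma L^{-18}(1+o(1)).
\end{equation}
\end{lemma}

\begin{proof}
In the variables $(U,U_s/\mu)$, the propagator of \eqref{eq:U} is bounded by $Ce^{\mu(s-s_1)}$. Passing to $(V,W)$ costs $L^C$. By Duhamel's formula in this exponential weight, the exact propagator differs from the limiting one by $\mathcal Ee^{\mu(s-s_1)}$. This proves the first assertion.

The normalized amplitude has $V(0)>0$ and $W(0)\le\mathcal E$. It therefore differs by $\mathcal Ee^{\mu s}$ from a solution of \eqref{eq:V} whose data satisfy $V(0)>0$, $V'(0)\ge0$ and have norm $1+\mathcal E$.

For this solution, comparison in \eqref{eq:U} gives $U\ge ce^{\mu s}$ when $x\ge1$. The ratio $\varrho=U_s/U$ solves $\varrho_s=\mu^2+x^2/\mathsf D-\varrho^2$ with $\varrho(0)\ge0$. Hence, with $\mu_+^2=\mu^2+\frac12$,
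\[
 \mu\tanh(\mu s)\le\varrho\le\mu_+\coth(\mu_+s).
\]
Thus $\beta\varrho^2=2+O(\beta)$ for $x\ge1$. On this range the exact amplitude satisfies
\[
 r:=-W/V=\varrho\,\mathsf D^{-1/2}-x^3/\mathsf D+\mathcal E,\qquad
 |w|=V(1+\mathcal E),\qquad |\xi|=\mathsf D^{1/2}+\mathcal E .
\]
By \eqref{eq:J},
\[
 \frac{\xi\cdot Mw}{\gamma V}=x^2+\beta+2\beta xr+\mathcal E=x^2+O(\sqrt\beta).
\]
This proves the positivity and the first part of \eqref{eq:renew}.

For the second part, Lemma~\ref{lem:reduce} gives, in the frame $(\bp,\bq,\bn)$,
\begin{align*}
 (\xi\times w)/V&=\bigl(-1+\mathcal E,\ -\kappa(\mathsf Dr+2x^3+\mathcal E),\ x^2+\mathcal E\bigr),\\
 Mw/V&=\bigl(\gamma+\mathcal E,\ -h\kappa(r+\mathcal E),\ \beta\gamma+\mathcal E\bigr).
\end{align*}
We have $h\kappa^2=\beta\gamma$ and $\mathsf Dr^2+2x^3r=\varrho^2-x^6/\mathsf D+\mathcal E$. Therefore
\[
 \frac{(\xi\times w)\cdot Mw}{\gamma V^2}
 =\beta\varrho^2-1+\frac{\beta x^2}{\mathsf D}+\mathcal E=1+O(\beta).
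\]
Dividing by $|\xi|$ at $x=L^9$ completes the proof.
\end{proof}

\subsection{The next shear}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
At level $L^3$ the parameters are $h'=P$ and $G'=\exp(L^{1/2})$. Let $t_1'$ be the time at which $x=L^9$, and let $T'=t_1'+P^{-1/4}$. Define
\[
 g=e^{\mu(s-s(T'))}\quad\text{on }[t_1,T'],\qquad g=g(t_1)\quad\text{on }[t_0,t_1].
\]
For $t\le t_1$, and also for $0\le x\le1$, we have $g\le e^{-L^3/5}$.

Multiply the amplitude of Lemma~\ref{lem:growth} by the positive constant that makes $|\xi||w|=P$ at $t_1'$. By Lemmas~\ref{lem:history} and~\ref{lem:growth}, $|w|\le P^Cg$ on $[t_0,T']$, and hypothesis (ii) of Proposition~\ref{prop:wave} holds. The exponents here are absolute. The quantity $\xi\cdot Mw$ is positive for $x\ge1$, and its absolute value is at most $P^Ce^{-L^3/5}$ at all earlier times. So hypothesis (i) holds as well.

Apply Proposition~\ref{prop:wave} to the ray $(\xi,w)$ on $[t_0,T']$. Then \eqref{eq:out1} gives (S1) and the Hessian bound. Formula \eqref{eq:out2} gives (S2) with background $B'=M$, because $|M|+|\dot M|\le ChG\le G'$. Formula \eqref{eq:renew} gives (S3) at level $L^3$. The estimate on $[t_0,t_1]$ follows from \eqref{eq:out3}, since $N(L)\le\log L$.
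\end{proof}

\section{Density of singularities in the smooth topology}\label{sec:smooth}

\subsection{A blow-up criterion}

\begin{theorem}\label{thm:criterion}
For every $s\ge3$ there is $L_s$ with the following property. Let $X$ carry a shear of level $L\ge L_s$ on $I=[t_0,T]$, with $H\le K$ and $K|I|^2\le1$. Let $u$ be its velocity. Then there is a smooth solution $u_\infty$ of \eqref{eq:euler} on an interval $[t_0,T_*)$, where $t_1<T_*\le T$, such that
\begin{equation}\label{eq:close}
 \|u_\infty(t_0)-u(t_0)\|_{H^s}\le e^{-L^2/3}.
\end{equation}
Its vorticity is unbounded along a particle path that starts within $e^{-L^2/3}$ of $X(t_0,0)$.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:step} repeatedly. This produces flows $X_j$ on decreasing intervals $[t_0,T_j]$, with shears of levels $L^{(j)}=L^{3^j}$ at increasing times $t^{(j)}$. The increments of $K$ add up to less than $1$, so $K|I|^2\le2$ at every step. The sequences $t^{(j)}$ and $T_j$ have a common limit $T_*$.

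Since $N(L^{(j)})\to\infty$, the flows converge on each compact subinterval of $[t_0,T_*)$, in every norm $\|\cdot\|_n$, to an Euler flow $X_\infty$. Moreover,
\begin{equation}\label{eq:tail}
 \|X_\infty-X_j\|_{N(L^{(j)})}\le3\exp\bigl(-(L^{(j)})^2/2\bigr)\quad\text{on }[t_0,t^{(j)}].
\end{equation}
By \eqref{eq:tail} and (S1), $M_\infty(t^{(j)},0)-M_j(t^{(j)},0)\to0$. By (S2), the antisymmetric part of $M_j(t^{(j)},0)$ tends to infinity. Hence the vorticity is unbounded along the particle with label $0$.

Finally, put $\eta=X_\infty-X$. Then
\[
 (u_\infty-u)\circ X_\infty=\dot\eta-\bigl(u\circ(X+\eta)-u\circ X\bigr).
\]
For fixed $s$ and large $L$, the chain rule and (S1) bound the left side of \eqref{eq:close} by $P^C\|\eta\|_{s+3}$. Now use \eqref{eq:tail} with $j=0$.
\end{proof}

\subsection{A model singularity}\label{sec:model}

Take a smooth solution on $\R^3$ whose gradient $B(t)=M(t,0)$ is nonzero at $t=0$. Since $B(0)$ is trace-free, there is a unit vector $\bq$ that is not an eigenvector of $B(0)$.

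For large $L$, let $I=[0,2h^{-1/4}]$. Choose $\bp\perp\bq$ so that the component of $B(t_1)\bq$ orthogonal to $\bq$ equals $\gamma(\bp+L^{-6}\bn)$, with $\gamma>0$. The number $\gamma$ has a positive limit as $L\to\infty$. Let $(m,v)$ be the ray of $B$ with $m=\bp$ and $v=h\bq$ at $t_1$. Then $m\cdot Bv>0$ throughout $I$.

Apply Corollary~\ref{cor:wave} with a sufficiently small $\varepsilon$. By \eqref{eq:MH}, the new flow satisfies (S2) and (S3), and its Hessian has an upper bound independent of $L$. Its $F,\dot F,\ddot F$ are $O(h)$, so a zoom gives (S1).

Theorem~\ref{thm:criterion} now provides a solution $w$ on $[0,T_*)$ that blows up at $T_*$. We fix this solution, together with the flows $X_j$ from the proof of that theorem. Their velocities $w_j$ converge to $w$ smoothly on compact subintervals of $[0,T_*)$. Their Hessians have a common upper bound $K_w$. We write $L_j$ for their levels.

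\subsection{Persistence in the presence of another flow}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Set $w_0=T_*w(0)$. By the symmetry $u\mapsto\lambda u(\lambda t)$, it suffices to treat $T=T_*$. Let $u$ be the solution with datum $u_0$, which is smooth slightly beyond $T_*$.

The pressure Hessian of $u$ may be large, so we use only a short final time interval. Choose $K\ge K_w+\sup|\nabla^2p|+2$, with the supremum taken up to a time slightly beyond $T_*$. Then choose times $t'<T_*<T'$ with $K(T'-t')^2\le1$.

Let $Y$ be the flow of $u$ on $[t',T']$, normalized by $Y(t')=\mathrm{id}$. Apply Lemma~\ref{lem:shadow} to $Y$ with $\delta=1/L_j$, letting $s=s_j\to\infty$ slowly. We obtain Euler flows $Y_j\to Y$ in every norm $\|\cdot\|_n$. For large $j$ they satisfy
\[
 [Y_j]_{\sigma(L_j)}\le\exp(C\log^2L_j)\le\tfrac18e^{L_j}.
\]
Let $u_j$ be their velocities.

Fix a large $j$. For $R\in\R^3$, solve \eqref{eq:euler} from the datum $w_j(t')+u_j(t',\cdot+R)$ at time $t'$. By (A3), if $|R|$ is large, this solution exists on $[t',T_j]$. It has a flow $\widetilde X$ such that
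\[
 \widetilde X(t,a)-X_j(t,a)-\bigl(Y_j(t,a+R)-a-R\bigr)\longrightarrow0
 \qquad(|R|\to\infty)
\]
in every norm $\|\cdot\|_n$.

Proposition~\ref{prop:step} left a factor $\frac12$ to spare in (S1) and (S2). Hence there is $R_j$, with $|R_j|\ge j$, for which $\widetilde X$ carries a shear of level $L_j$ on $[t',T_j]$ and satisfies $\widetilde H\le K$. Theorem~\ref{thm:criterion} gives solutions that blow up at times tending to $T_*$. Their values at time $t'$ are
\begin{equation}\label{eq:tprime}
 w(t')+u(t',\cdot+R_j)+o(1)\qquad\text{in every }H^s .
\end{equation}

On the fixed interval $[0,t']$, the fields $w+u(\cdot+R_j)$ are bounded in every $H^s$. They solve \eqref{eq:euler} up to errors tending to zero in every $H^s$. By (A2), the solutions with values \eqref{eq:tprime} extend backward to time zero, where they equal $w(0)+u_0(\cdot+R_j)+o(1)$. Translating by $R_j$ proves \eqref{eq:lifespan}.
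\end{proof}

\section{Immediate blow-up in the Lipschitz topology}\label{sec:lip}

\subsection{Prescribing the strain by nested waves}

In this subsection we consider smooth curves $F:[0,T]\to SL(3)$ with $F(0)=\Id$ and with symmetric $H$. A \emph{chain} is a finite sequence of such curves, each obtained from the preceding one by \eqref{eq:move} with $\vartheta=1$. The curves $F^\vartheta$ with $0\le\vartheta\le1$ are its \emph{intermediate curves}.

Define the vorticity $\Omega$ by $M-M\tp=\Omega\times{}$. Symmetry of $H$ means that $\Omega(t)=F(t)\Omega(0)$. For any ray, \eqref{eq:ray} and $\operatorname{tr}M=0$ show that $b=m\times v$ satisfies
\begin{equation}\label{eq:b}
 \dot b=Mb+(\Omega\cdot m)v .
\end{equation}

Choose a unit vector $e_3$ with $\Omega(0)\in\R e_3$, and put $e(t)=F(t)e_3$. For $\xi_0\perp e_3$, the covector $m=F^{-\mathsf T}\xi_0$ is orthogonal to $e$ and to $\Omega$. By \eqref{eq:b},
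\begin{equation}\label{eq:planar}
 v=c\,\frac{e\times m}{|m|^2},\qquad c\in\R,
\end{equation}
is an amplitude over $m$. We call these rays \emph{planar}. Adding one by \eqref{eq:move} does not change $e(t)$, and it keeps $\Omega$ parallel to $e$.

Choose an orthonormal frame $e_1(t),e_2(t)$ of $e(t)^\perp$, positively oriented with respect to $e$, and identify this plane with $\mathbb C$. Put
\[
 S_1=e_1\otimes e_1-e_2\otimes e_2,\qquad S_2=e_1\otimes e_2+e_2\otimes e_1 .
\]
Let $\varsigma_1S_1+\varsigma_2S_2$ be the trace-free symmetric part of $M$ on $e^\perp$, and let $\varsigma=\varsigma_1+i\varsigma_2$. Planar covectors satisfy
\begin{equation}\label{eq:complex}
 \dot m=\ell\,m-\varsigma\,\overline m
\end{equation}
for some function $\ell(t)$. We rotate the frame, without changing it at $t=0$, so that $\ell$ is real.

\begin{lemma}\label{lem:runge}
Suppose that $\varsigma_1>0$ on $[0,T]$. Let $S=\psi(t)S_1+\varphi(t)S_2$, where $\psi,\varphi$ are smooth and $\psi\ge0$. For every $\varepsilon>0$ there is a chain starting at $F$ with the following properties, distances being measured in $C^1([0,T])$.
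\begin{enumerate}
\item[(i)] The gradient $\dot FF^{-1}$ of each intermediate curve is within $\varepsilon$ of the segment $\{M+\lambda S:0\le\lambda\le1\}$.
\item[(ii)] The gradient of the last curve is within $\varepsilon$ of $M+S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $Se=0$, the curves with gradient $M+\lambda S$ all have the same $e(t)$ and the same $\ell(t)$. They also have $\operatorname{Re}\varsigma>0$. For such a curve, write the solution of \eqref{eq:complex} as
\[
 m=\alpha_1\xi_0+\alpha_2\overline{\xi_0},\qquad \nu=\alpha_2/\alpha_1,\qquad |\nu|<1 .
\]

\emph{The curve $\nu$ is an embedded arc.}
We compute $\dot\nu=-\varsigma(|\alpha_1|^2-|\alpha_2|^2)/\alpha_1^2\neq0$. To prove injectivity, remove the real factor $\exp\int\ell$ from $m$. Then
\[
 \frac{\mathrm d}{\mathrm dt}\operatorname{Re}m^2=-2\operatorname{Re}\varsigma\,|m|^2<0 .
\]
If $\nu$ took the same value at two times, the propagator between them would be multiplication by a complex number $\lambda_0$. We would have $\operatorname{Re}((\lambda_0^2-1)m^2)<0$ for all $m\neq0$, which is impossible.

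Embedded arcs form an open set in $C^1$. After decreasing $\varepsilon$, we may therefore assume that $\nu$ is an embedded arc for every curve that has the given $e(t)$ and whose gradient is within $\varepsilon$ of the segment. Call this set of curves $\mathcal U$. We may assume the same for the closure of $\mathcal U$ in the $C^1$ topology of $F$.

\emph{Sums of planar rays approximate $S$.}
For the ray \eqref{eq:planar}, the matrix $v\otimes m$ annihilates $e$ and acts on $e^\perp$ by
\[
 z\longmapsto\frac{ic|e|}2\Bigl(z+\frac m{\overline m}\,\overline z\Bigr).
\]
With $\omega=\xi_0/\overline{\xi_0}$ on the unit circle,
\[
 \frac m{\overline m}=\frac{\alpha_1}{\overline{\alpha_1}}\,\frac{\omega+\nu}{1+\overline\nu\omega}
 =\frac{\alpha_1}{\overline{\alpha_1}}\Bigl(\nu+(1-|\nu|^2)\sum_{j\ge1}(-\overline\nu)^{j-1}\omega^j\Bigr).
\]
Integrate over $\omega$, taking for $c(\omega)$ a real trigonometric polynomial of mean zero. The term in $z$ disappears. The Fourier coefficients of $c$ with negative index are arbitrary. Hence the coefficient of $\overline z$ can be made equal to
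\[
 |e|\,\frac{\alpha_1}{\overline{\alpha_1}}\,(1-|\nu|^2)\,\mathcal P(\overline\nu)
\]
for any complex polynomial $\mathcal P$. By (A4), these functions are dense in $C^1([0,T];\mathbb C)$. Passing to Riemann sums, we find, for each curve in the closure of $\mathcal U$, finitely many pairs $(c_i,\xi_{0,i})$ with
\begin{equation}\label{eq:sum}
 \Bigl\|\sum_iv_i\otimes m_i-S\Bigr\|_{C^1}<\varepsilon/4 .
\end{equation}

\emph{Construction of the chain.}
The left side of \eqref{eq:sum} is continuous in $F\in C^1$. The set $\mathcal U$ is bounded in $C^2$, hence precompact in $C^1$. So finitely many families $(c_i,\xi_{0,i})$ suffice for all curves in $\mathcal U$.

Let $n$ be large. Given the current curve, choose one of these families that satisfies \eqref{eq:sum}, and add its rays one after another with coefficients $c_i/n$. By \eqref{eq:MH}, the gradient changes by $n^{-1}\sum v_i\otimes m_i+o(n^{-1})$ in $C^1$. The intermediate changes are $O(n^{-1})$. Both estimates are uniform on $\mathcal U$.

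By induction, after $j$ such rounds the gradient is within $\varepsilon j/(2n)$ of $M+(j/n)S$. All curves therefore stay in $\mathcal U$, and $n$ rounds prove the lemma.
\end{proof}

\subsection{Growing the first shear}

\begin{proof}[Proof of Theorem~\ref{thm:lip}]
We may assume $x_0=0$. Choose $e_3$ with $\curl u_0(0)\in\R e_3$. After a small smooth change of $u_0$ that preserves $\curl u_0(0)$, the trace-free symmetric part of $Du_0(0)$ on $e_3^\perp$ is nonzero. Choose $e_1(0)$ so that $\varsigma(0)>0$.

For large $L$ put
\[
 \tau=\exp(-L^{2/3}),\qquad A=L^{1/2},\qquad t_1=L^{1/4},\qquad
 t_0=t_1-\tfrac12,\qquad T=t_1+h^{-1/4}.
\]
Replace the solution $u$ by $\tau u(\tau t)$. Since $\tau T\to0$, the rescaled solution exists on $[0,T]$, its gradient is $O(\tau)$, and $\varsigma_1>0$ along the particle $0$. It suffices to find a perturbation of size $o(\tau)$ in $C^1\cap L^2$ that blows up by time $T$.

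\emph{Step 1: the strain.}
Choose a smooth $\psi$ with $0\le\psi\le A$, $\psi(0)=0$, and $\psi=A$ for $t\ge1$. Choose a smooth $\varphi$ supported in $|t-t_1|\le L^{-1}$, with
\[
 \varphi(t_1)=-\frac{AL^{-6}}{\sqrt2},\qquad |\varphi|\le AL^{-6},\qquad |\dot\varphi|\le CAL^{-5}.
\]
Let $S=\psi S_1+\varphi S_2$ and $B=M(\cdot,0)+S$. The frame turns by at most $O(\tau L)$. Thus, in the fixed frame at time zero,
\begin{equation}\label{eq:B}
 B=\psi\operatorname{diag}(1,-1,0)+\varphi S_2+O(\tau L^2).
\end{equation}
On $I=[t_0,T]$ the function $\psi$ is constant. So for $0\le\lambda\le1$ the Hessian belonging to $M+\lambda S$ satisfies
\begin{equation}\label{eq:Hlambda}
 H=-\lambda^2S^2-\lambda\dot\varphi S_2+O(\tau L^2)\le\tfrac12\quad\text{on }I .
\end{equation}

\emph{Step 2: the growing ray.}
Consider rays of $B$ with $m(0)\perp e_1$ for which $b(0)=m(0)\times v(0)$ is a positive multiple of $e_1$. The vorticity of $B$ is $O(\tau)$, so the last term in \eqref{eq:b} is $O(\tau)|b|$. The matrix $\operatorname{diag}(1,-1,0)-\Id$ is nonpositive and annihilates $e_1$. Duhamel's formula and \eqref{eq:B} therefore give
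\begin{equation}\label{eq:bgrowth}
 b(t)=|b(0)|\,e^{\int_0^t\psi}\Bigl(e_1+O\Bigl(\tau L^3+\int_0^t|\varphi|\Bigr)\Bigr).
\end{equation}

Since $m\perp b$, at the time $t_2=t_1-L^{-1}$ the covectors of these rays fill a plane within $O(\tau L^3)$ of $e_1^\perp$. Choose the ray with
\[
 m(t_2)=(e_2+e_3)/\sqrt2+O(\tau L^3),
\]
and normalize it by $|b(t_1)|=h$. By \eqref{eq:bgrowth},
\begin{equation}\label{eq:seed}
 |b(0)|\le2he^{-A(t_1-1)}=o(\tau),\qquad |b|\le1\quad\text{on }[0,t_0].
\end{equation}

We use the frame $\bp=m/|m|$, $\bn=b/|b|$, $\bq=\bn\times\bp$ of this ray. On $[t_0,t_2]$, errors are amplified by at most $e^{CA}=\tau^{-o(1)}$. Hence, up to $O(\tau^{1/2})$,
\[
 \bp=(0,\cos\theta,\sin\theta),\qquad \bq=(0,-\sin\theta,\cos\theta),\qquad
 \cot\theta=e^{A(t-t_2)} .
\]
It follows that $\bp\cdot B\bq=A\cos\theta\sin\theta+O(\tau^{1/3})>0$ on $[t_0,t_2]$.

On $[t_2,T]$ the angle $\theta$ is $\pi/4+o(1)$, and $\bn=e_1+O(AL^{-7})$. There $\bp\cdot B\bq=\frac A2(1+o(1))$. At $t_1$ we also have
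\[
 \bn\cdot B\bq=-\varphi(t_1)\sin\theta+O(A^2L^{-7})=\frac A2L^{-6}(1+o(1)).
\]
Thus (S3) holds, and $m\cdot Bv>0$ on all of $I$.

\emph{Step 3: an exact flow.}
Take the chain of Lemma~\ref{lem:runge}, with a tolerance as small as we wish after $L$ has been fixed. Append one more step, using the ray with the initial data chosen in Step~2.

Realize the steps one after another by Corollary~\ref{cor:wave}. There are finitely many steps, and rays depend continuously on the underlying curve. All errors can therefore be made arbitrarily small. We obtain an Euler flow $X'$ on $[0,T]$ with the following properties.
\begin{itemize}
\item $X'$ is arbitrarily close to the original flow in $C^1([0,T];L^2\cap L^\infty)$.
\item Outside an arbitrarily small ball of labels, $F'(\cdot,a)$ is arbitrarily close in $C^2$ to $F(\cdot,a)$.
\item Inside that ball, $F'(\cdot,a)$ is arbitrarily close in $C^2$ to an intermediate curve.
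\item $M'(\cdot,0)$ is arbitrarily close in $C^1$ to $B+v\otimes m$.
\end{itemize}

Let $u'$ be its velocity. Since $S(0)=0$, the first bound in \eqref{eq:seed} shows that $u'(0)$ is within $o(\tau)$ of the original datum in $C^1\cap L^2$. The second bound shows that $|Du'|\le CA$ on $[0,t_0]$.

By \eqref{eq:Hlambda}, \eqref{eq:MH} and the positivity of $m\cdot Bv$, we have $H'\le1$ on $I$. Condition (S2) holds. Also $F',\dot F',\ddot F'$ are bounded by $\exp(CL^{3/4})$. For the last step of the chain, this bound follows from the explicit formula \eqref{eq:move}.

After a sufficiently strong zoom, $X'$ therefore carries a shear of level $L$ on $I$. We may assume in addition that $\|Du'\|_{W^{3,\infty}}\le CA$ on $[0,t_0]$.

\emph{Step 4: blow-up.}
Theorem~\ref{thm:criterion} gives a solution that blows up by time $T$ and differs from $u'$ at time $t_0$ by at most $e^{-L^2/3}$ in $H^3$. By (A2), it extends smoothly backward to time zero. There the difference has $H^3$ norm at most
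\[
 \exp(CAt_1-L^2/3)=o(\tau).
\]
The same Gronwall factor controls the starting point of the singular particle, which therefore tends to $0$ as $L\to\infty$.

We have $H^3\subset C^1$. Undoing the zoom preserves the maximum of the gradient and decreases the $L^2$ and $L^\infty$ norms. Undoing the time scaling, we obtain data that converge to $u_0$ in $C^1\cap L^2$ and whose lifespans are at most $\tau T\to0$.
\end{proof}

\subsection{Instability and generic growth}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Theorems~\ref{thm:smooth} and~\ref{thm:lip}, a stationary solution is a limit of data whose vorticity becomes unbounded. Each norm in (i) controls the maximum of the vorticity. This proves (i).

For $n\in\mathbb N$, let $\mathcal O_n$ be the set of $u_0\in\Hd(\R^3)$ such that $\|\curl u(t)\|_{L^\infty}>n$ for some $t<T^*(u_0)$. This set is open by (A2), and it is dense by Theorem~\ref{thm:smooth} and (A1). The intersection of the sets $\mathcal O_n$ is the residual set required in (ii).
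\end{proof}

\appendix
\section{Classical facts used in the proofs}\label{app}

\textbf{(A1) Existence and continuation} \cite{BKM,MB}.
Each datum in $\Hd$ has a unique maximal solution, which is smooth in time with values in $\Hd$. If $T^*<\infty$, then $\int_0^{T^*}\|\curl u\|_{L^\infty}\dd t=\infty$. In particular, a solution that stays bounded in $H^3$ remains smooth.

\textbf{(A2) Stability} \cite[Chapter~3]{MB}.
Let $u$ solve \eqref{eq:euler}, and let the divergence-free field $U$ solve it with an error $f$. For integers $s\ge3$, the usual energy estimate for $d=u-U$ reads
\[
 \Bigl|\frac{\mathrm d}{\mathrm dt}\|d\|_{H^s}\Bigr|
 \le C_s\bigl(\|DU\|_{W^{s,\infty}}+\|d\|_{H^s}\bigr)\|d\|_{H^s}+\|f\|_{H^s}.
\]
With (A1), this gives existence and closeness in both time directions, as long as the resulting bound on $\|d\|_{H^s}$ stays below one.

\textbf{(A3) Distant superposition.}
Let $u$ and $w$ be solutions in $\Hd(\R^3)$ on a compact time interval. Products of derivatives of $w$ with derivatives of $u(\cdot+R)$ tend to zero in every $H^s$ as $|R|\to\infty$, uniformly in time. By (A2), the solution that starts from $w+u(\cdot+R)$ exists on the whole interval for large $|R|$. It differs from this sum by $o(1)$ in $C^1_tH^s$, for every $s$.

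In the same way, the identity plus the sum of the two displacements solves the particle equation of the new velocity up to $o(1)$. By Gronwall's inequality, it differs from the flow with the same initial value by $o(1)$ in every norm $\|\cdot\|_s$.

\textbf{(A4) Approximation on an arc} \cite[Chapter~20]{Rud}.
By Mergelyan's theorem, polynomials are uniformly dense in the continuous functions on a simple arc in $\mathbb C$. Let $\nu:[0,T]\to\mathbb C$ be a $C^1$ embedding and let $f\in C^1([0,T];\mathbb C)$. Approximating $\dot f/\dot\nu$ and integrating shows that $f$ is a $C^1$ limit of polynomials in $\nu$.

\end{document}
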